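\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\zo}{\{0,1\}}
\newcommand{\IND}{\mathsf{IND}}
\newcommand{\OMB}{\mathsf{OMB}}
\newcommand{\AND}{\mathsf{AND}}
\newcommand{\NP}{\mathsf{NP}}
\newcommand{\PNP}{\mathsf{P}^{\mathsf{NP}}}
\newcommand{\DLcc}{\mathsf{DL}_{\mathrm{cc}}}
\newcommand{\DLdt}{\mathsf{DL}_{\mathrm{dt}}}
\newcommand{\DLm}{\mathsf{DL}_{\mathrm{dt}}^{m}}
\newcommand{\Mid}{\mathsf{mid}}
\newcommand{\Bg}{\mathsf{big}}
\newcommand{\test}{\mathsf{test}}
\newcommand{\KL}{\mathrm{KL}}
\newcommand{\defi}{\mathrm{def}}
\newcommand{\codim}{\mathrm{codim}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ent}{\mathbb{H}}
\newcommand{\MI}{\mathbb{I}}
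\newcommand{\cL}{\mathcal{L}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}

\title{Lifting decision lists and $\PNP$ with a constant-size gadget}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove lifting theorems for decision lists, and for communication with an $\NP$ oracle, in which the gadget has constant size. The known theorems for these models, due to G\"o\"os, Kamath, Pitassi and Watson [CCC'17], use an Index gadget whose size is polynomial in the arity $n$ of the outer function. We show the following for the Index gadget $\IND_m$, for every $m$ above an absolute constant.
\begin{itemize}
\item For every partial function or relation $f$, a decision list of $L$ rectangles for $f\circ\IND_m$ yields a decision list for $f$ of width $O(\log L/\log m)$ and length at most $nL^5$.
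\item For total $f$, the logarithm of the length of the shortest rectangle list for $f\circ\IND_m$ is $\Theta(\min(\log s+w\log m))$, where the minimum is over lists for $f$ of length $s$ and width $w$. Thus the lifting is tight even when $m$ is constant.
\item A $\PNP$ protocol of cost $c$ for $f\circ\IND_m$ yields a $\PNP$ decision tree for $f$ of the same shape and of cost $O(c^2/\log m)$.
\end{itemize}
All three results follow from one entropy inequality. Given any distribution on a rectangle whose two marginals have nearly full entropy, it finds a subcube of small codimension that lies in the image of the rectangle and captures a noticeable part of the distribution. As an application, we show that computing Odd-Max-Bit of the intersection of two subsets of $[N]$ with $t$ oracle queries costs $\Omega(N/2^t)$. This is optimal up to an additive $O(t\log N)$.
\end{abstract}

\section{Introduction}

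Let $f$ be a function on $n$ bits and let $g$ be a two-party Boolean function, called the gadget. In the composed problem $f\circ g$, Alice holds $x_1,\dots,x_n$, Bob holds $y_1,\dots,y_n$, and they must output $f(g(x_1,y_1),\dots,g(x_n,y_n))$. A lifting theorem converts a protocol for $f\circ g$ into a query algorithm for $f$. Such theorems are known for deterministic, nondeterministic, randomized and dag-like protocols~\cite{RM99,GPW18,GLM16,GPW20,GGKS20}. The usual gadget is the Index function $\IND_m(x,y)=y_x$, where $x\in[m]$ and $y\in\zo^m$.

In all of these theorems the gadget grows with $n$, and this weakens the resulting lower bounds. G\"o\"os, Lovett, Meka, Watson and Zuckerman~\cite{GLM16} asked whether a gadget of constant size suffices. Lovett, Meka, Mertz, Pitassi and Zhang~\cite{LMM22} brought the Index gadget down to nearly linear size for deterministic protocols. Beame and Koroth~\cite{BK23} showed that a disperser property on which the known simulations rely fails for $m\le\log n-\omega(1)$.

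Constant-size gadgets have been handled in more special situations. These include lifting from approximate degree~\cite{She11} and from critical block sensitivity~\cite{GP18}, one-way protocols~\cite{MSS22}, and protocols in which a player may only send parities~\cite{BK23,CMSS23}. Recently Pabbaraju~\cite{Pab26} lifted the certificate complexity of one particular DNF with a three-bit gadget.

This paper answers the question on gadget size for two closely related models: decision lists, and protocols with an $\NP$ oracle. We place no restriction on the outer function or on the players. Our results are stated below, and the formal definitions are in Section~\ref{sec:prelims}. Throughout, $m_0:=2^{128}$. We have not tried to optimize this constant.

\subsection{Decision Lists}

A decision list~\cite{Riv87} is a sequence of labelled sets, and its output is the label of the first set that contains the input. In the query model the sets are terms (conjunctions of literals), and $\DLdt(f)$ denotes the least width of a list for $f$. In the communication model the sets are rectangles, and $\DLcc(F)$ denotes the logarithm of the least length of a list for $F$. Rectangle lists were introduced under the name of overlays by Papakonstantinou, Scheder and Song~\cite{PSS14}, who related them to space-bounded communication.

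G\"o\"os, Kamath, Pitassi and Watson~\cite{GKPW19} proved that $\DLcc(f\circ\IND_m)=\Theta(\DLdt(f)\log n)$ when $m$ is a sufficiently large polynomial in $n$. Our first result removes the dependence of $m$ on $n$. It also bounds the length of the resulting list.

\begin{theorem}\label{thm:list}
Let $m\ge m_0$ and let $f$ be a relation on $\zo^n$. If $f\circ\IND_m$ is computed by a list of $L$ rectangles, then $f$ is computed by a list of at most $nL^5$ terms, each of width at most $9\log L/\log m$.
\end{theorem}

For small gadgets, width alone cannot determine the communication cost: the OR function has width one, but its composition needs at least $n$ rectangles. We therefore define
\[
\DLm(f):=\min\{\log s+w\log m:\ f\text{ has a list of $s$ terms of width at most $w$}\}.
\]
This measure gives a tight answer for all $m\ge m_0$.

\begin{corollary}\label{cor:tight}
Let $m\ge m_0$. Every relation $f$ on $\zo^n$ satisfies
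\[
\DLcc(f\circ\IND_m)\le\DLm(f)\le 14\,\DLcc(f\circ\IND_m)+\log n .
\]
If $f$ is a total function, then $\DLm(f)\le 15\,\DLcc(f\circ\IND_m)$.
\end{corollary}

\begin{remark}
$\IND_m$ is a submatrix of Inner Product and of Set Intersection on $m$ bits. Hence Theorem~\ref{thm:list} also holds with these gadgets on a constant number of bits.
\end{remark}

To simulate a cover by rectangles, it would be enough to show that the image of a large rectangle contains some large subcube. A list needs more, because a rectangle can be hidden behind those that precede it. We must account for \emph{every} entry of the earlier rectangles, apart from a few rows and columns that can be deleted. By duality, this means handling distributions on a rectangle whose marginals are nearly uniform but whose correlation is arbitrary.

The next theorem does this, and is the main ingredient of our proofs. In it, $g$ is the restriction of $\IND_m$ in which Bob's string has the form $(v,\neg v)$, the map $G$ applies $g$ to each of the $n$ blocks, and $\defi(\cdot)$ denotes entropy deficiency.

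\begin{theorem}\label{thm:subcube}
Let $m\ge m_0$ be a power of two. Let $A\times B$ be a rectangle in the domain of $G$, and let $(X,Y)$ be any jointly distributed pair with values in $A\times B$. Then there is a subcube $C\subseteq G(A\times B)$ with
\[
\log\frac{1}{\Pr[G(X,Y)\in C]}+\frac{\log m}{2}\cdot\codim(C)\ \le\ 2\,\bigl(\defi(X)+\defi(Y)\bigr).
\]
\end{theorem}

In particular, the image of a rectangle of density $2^{-c}$ contains a subcube of codimension $O(c/\log m)$. A statement of this form was conjectured for $\IND_m$ in~\cite{LMM22} and refuted for small $m$ in~\cite{BK23}. That counterexample uses blocks in which Bob's string is constant, and $g$ has no such strings.

We prove Theorem~\ref{thm:subcube} by eliminating the blocks one at a time. At each block, each player keeps the prefixes whose set of continuations passes a test. The elimination is in the style of Frankl and R\"odl~\cite{FR87}, and the surviving trees are variants of the winning sets of Salo and T\"orm\"a~\cite{ST14} and the prefix-thick sets of Meir~\cite{Mei23}. Usually the two tests guarantee that both gadget values can be produced. If such tests would discard the prefix of $X$ or of $Y$, we may have to use a pair of tests that guarantees only the value $g(X_i,Y_i)$. We call such a block \emph{forced}.

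Each forced block accounts for $\Omega(\log m)$ bits of deficiency. However, naming it takes $\log n$ bits, and this is what would make the gadget grow. To avoid this cost, we use the tests of forced blocks also as harmless decoys, at a constant rate. A player who sees only his or her own tests then learns little about which blocks are forced. Hiding a small set inside a random one is familiar from the proof of the improved sunflower lemma~\cite{ALWZ21}.

This bounds the codimension. To bound $\Pr[G(X,Y)\in C]$, we re-choose Alice's tests so that the blocks that remain forced lie in a small set that carries little information about $(X,Y)$. Here we use the fact that two large families have members with few common elements. Mande, Sanyal and Sherif~\cite{MSS22} used a result of this type, the intersection theorem for integer sequences~\cite{AK98,FT99}, to obtain a constant-size gadget for one-way protocols. The version we need is entropic, and we derive it with Marton's coupling~\cite{Mar86}.

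\subsection{Protocols with an NP Oracle}

In a $\PNP$ protocol~\cite{BFS86}, the players adaptively ask whether their input lies in a union of rectangles, and pay the logarithm of the number of rectangles. In a $\PNP$ decision tree, each query is a DNF and costs its width. Denote the two complexity measures by $\PNP_{\mathrm{cc}}$ and $\PNP_{\mathrm{dt}}$.

The main theorem of~\cite{GKPW19} is that $\PNP_{\mathrm{cc}}(f\circ\IND_m)=\Omega\bigl((\PNP_{\mathrm{dt}}(f)\log n)^{1/2}\bigr)$, again for $m$ polynomial in $n$. Pitassi, Shirley and Watson~\cite{PSW21} proved lifting for the levels of the Boolean hierarchy, also with a growing gadget. We obtain the bound of~\cite{GKPW19} for all $m\ge m_0$, and our simulation preserves the number of queries.

\begin{theorem}\label{thm:pnp}
Let $m\ge m_0$ and let $f$ be a relation on $\zo^n$. If $f\circ\IND_m$ has a $\PNP$ protocol of cost $c$, then $f$ has a $\PNP$ decision tree of the same shape in which every query has width at most $9c/\log m$. Consequently,
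\[
\PNP_{\mathrm{cc}}(f\circ\IND_m)\ \ge\ \tfrac13\sqrt{\PNP_{\mathrm{dt}}(f)\cdot\log m}.
\]
\end{theorem}

Since the gadget has constant size, the theorem can give bounds that are linear in the input length. We illustrate this with the Odd-Max-Bit function $\OMB_N$, which equals $1$ if and only if its input is nonzero and the last $1$ is in an odd position.

\begin{corollary}\label{cor:omb}
For all $N,t\ge1$, the least cost of a $\PNP$ protocol of depth at most $t$ for $\OMB_N\circ\AND$ is $\Omega(N/2^t)$ and $O(N/2^t+t\log(2N))$.
\end{corollary}

The square root in Theorem~\ref{thm:pnp} is also present in~\cite{GKPW19}, and we do not know whether it is necessary. Our results do not give lifting to ordinary deterministic or randomized decision trees.

\subsection{Organization}

Section~\ref{sec:prelims} contains the definitions and the facts from information theory that we use. Section~\ref{sec:subcube} proves Theorem~\ref{thm:subcube}. Section~\ref{sec:lifting} derives the lifting theorems and their corollaries. Appendix~\ref{app:coupling} proves the coupling inequality.

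\section{Preliminaries}\label{sec:prelims}

Logarithms are to base $2$. We regard a string in $\zo^n$ also as a subset of $[n]$. A \emph{subcube} is the set of strings satisfying a term, and its codimension is the width of that term. A \emph{relation} on $\zo^n$ gives each input a nonempty set of valid outputs. A partial function is a relation in which all outputs are valid outside the promise. A \emph{submatrix} of a gadget is its restriction to a rectangle.

\begin{definition}[The gadget $g$]
Let $m$ be even and let $d=m/2$. Let $\cL$ be the set of the $m$ literals on $d$ variables, and let $\cY=\zo^d$. Define $g:\cL\times\cY\to\zo$ by $g(\ell,v)=1$ if and only if the assignment $v$ satisfies the literal $\ell$. Define $G:\cL^n\times\cY^n\to\zo^n$ by $G(x,y)_i=g(x_i,y_i)$.
\end{definition}

Identifying $v$ with the truth values of all $m$ literals shows that $g$ is a submatrix of $\IND_m$. Every row and every column of $g$ is balanced. Hence, for every $z$, the uniform distribution on $G^{-1}(z)$ has uniform marginals.

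\subsection{Decision Lists and Oracle Trees}

\begin{definition}[Decision list]
A decision list is a sequence of labelled sets that together cover the domain. It computes a relation if, for every input, the label of the first set containing that input is a valid output.
\end{definition}

\begin{definition}[$\PNP$ protocol and decision tree]
A $\PNP$ protocol is a binary tree whose leaves are labelled with outputs. Each internal node holds some number $q\ge1$ of rectangles and costs $1+\lceil\log q\rceil$. An input moves to the yes-child if it lies in one of these rectangles, and to the no-child otherwise. The cost of the protocol is the largest total cost of a root-to-leaf path. A $\PNP$ decision tree is defined in the same way, except that each internal node holds a DNF and costs its width.
\end{definition}

Sending one bit is the special case $q=1$, so ordinary communication counts towards both the cost and the depth.

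\subsection{Information Theory}

We write $\Ent$ for entropy, $\MI$ for mutual information and $\KL$ for relative entropy. For a random variable $Q$ with values in a finite set $\Omega$, let $\defi(Q)=\log|\Omega|-\Ent(Q)$. We write $\KL(Q\mid W\,\|\,\theta)$ for the average, over $W$, of the relative entropy between the conditional law of $Q$ and the distribution $\theta$.

We use the chain rule, data processing, Pinsker's inequality and the following standard facts (see~\cite{CT06}).
\begin{enumerate}
\item[(F1)] If $q\ge0$ and $\sum_\omega q(\omega)\le1$, then $\Ent(Q)\le\E\log(1/q(Q))$.
\item[(F2)] $\KL(Q\mid W\,\|\,\theta)=\MI(Q;W)+\KL(Q\,\|\,\theta)$. In particular, conditioning on more variables cannot decrease the left side.
\item[(F3)] $\KL((Q,Q')\,\|\,\theta\times\theta')\ge\KL(Q\,\|\,\theta)+\KL(Q'\,\|\,\theta')$.
\item[(F4)] (Han's inequality.) If $Q$ has $a$ coordinates and $K$ is a uniformly random set of $b$ of them, then $\E_K\Ent(Q_K)\ge\frac ba\Ent(Q)$.
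\end{enumerate}

Let $\cB$ be the distribution of a bit that equals $1$ with probability $1/3$. The following claim is proved in Appendix~\ref{app:coupling}.

\begin{claim}\label{claim:coupling}
Any two distributions $\mu,\mu'$ on $\zo^n$ have a coupling $(S,T)$ such that
\[
\E|S\cap T|\le\KL(\mu\,\|\,\cB^n)+\KL(\mu'\,\|\,\cB^n).
\]
\end{claim}

\section{Subcubes in the Image of a Rectangle}\label{sec:subcube}

In this section we prove Theorem~\ref{thm:subcube}. Fix a power of two $m\ge m_0$, and let $d=m/2$ and $r=3\log m$.

\subsection{Tests}

A \emph{pattern} is a set of $d/8$ literals on distinct variables. The pattern $\bar\rho$ is obtained from $\rho$ by negating every literal.

\begin{definition}[Tests]
A test is $\Mid$, $\Bg$, or a pattern $\rho$. Sets $U\subseteq\cL$ and $V\subseteq\cY$ pass these tests under the following conditions.
\begin{center}
\begin{tabular}{c|c|c}
test & $U$ passes if & $V$ passes if\\ \hline
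$\Mid$ & $|U|\ge r$ & $|V|>2^{d-r}$\\
$\Bg$ & $|U|>d$ & $|V|>2^{d-1}$\\
$\rho$ & $U\cap\rho\ne\emptyset$ & some $v\in V$ satisfies all literals of $\rho$
\end{tabular}
\end{center}
A pair of tests $(\sigma,\tau)$ \emph{allows} a bit $b$ if $b\in g(U\times V)$ whenever $U$ passes $\sigma$ and $V$ passes $\tau$. The pair is \emph{free} if it allows both bits.
\end{definition}

\begin{claim}\label{claim:free}
The pair $(\Mid,\Mid)$ is free, and so is every pair in which at least one test is $\Bg$. For every pattern $\rho$, the pair $(\rho,\rho)$ allows $1$ and the pair $(\bar\rho,\rho)$ allows $0$.
\end{claim}
\begin{proof}
The empty set passes no test. Suppose that $U$ and $V$ are nonempty and $g$ is constant on $U\times V$. Then $U$ does not contain a literal together with its negation, so $|U|\le d$. Moreover, all members of $V$ agree on the $|U|$ variables that appear in $U$, so $|V|\le2^{d-|U|}$. Thus neither set passes $\Bg$, and they do not both pass $\Mid$. The statement about patterns is immediate from the definition.
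\end{proof}

We call the pairs $(\rho,\rho)$ and $(\bar\rho,\rho)$ \emph{forcing}.

\begin{definition}[Winning sequences]
Let $A\subseteq\cL^n$ and let $\sigma=(\sigma_1,\dots,\sigma_n)$ be a sequence of tests. Set $A_n=A$. For $i=n,\dots,1$ and $x'\in\cL^{i-1}$, the \emph{fiber} over $x'$ is $\{\ell:(x',\ell)\in A_i\}$. Let $A_{i-1}$ be the set of those $x'$ whose fiber passes $\sigma_i$. We say that $\sigma$ is \emph{winning} for $A$ if $A_0$ contains the empty string. For $B\subseteq\cY^n$, define the sets $B_i$ and winning sequences in the same way.
\end{definition}

Note that $A_i$ depends only on $A$ and on $\sigma_{i+1},\dots,\sigma_n$.

\begin{claim}\label{claim:game}
Let $\sigma$ be winning for $A$ and let $\tau$ be winning for $B$. If $(\sigma_i,\tau_i)$ allows $z_i$ for every $i$, then $z\in G(A\times B)$.
\end{claim}
\begin{proof}
Start with the empty prefixes in $A_0\times B_0$. Given prefixes in $A_{i-1}\times B_{i-1}$, their fibers pass $\sigma_i$ and $\tau_i$. So they extend to prefixes in $A_i\times B_i$ whose $i$th gadget value is $z_i$.
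\end{proof}

We next fix a reference distribution $\Pi$ on free pairs. With $\rho$ a uniformly random pattern, $\Pi$ is given by
\[
(\Mid,\Mid):\ \tfrac{60}{64},\qquad(\Bg,\Bg):\ \tfrac{2}{64},\qquad(\rho,\Bg):\ \tfrac1{64},\qquad(\Bg,\rho):\ \tfrac1{64}.
\]
Its two marginals are equal, and we denote them by $\pi$. The last two kinds of pairs are the decoys mentioned in the introduction.

The following object is used to bound the probability of the subcube. It describes Alice's test by a symbol $M$ and a switch $S$, and it hides the forcing pairs among random marks $T$.

\begin{definition}[Record]
Let $(\sigma,\tau)$ be forcing or in the support of $\Pi$. Its \emph{record} is the random triple $(M,S,T)$ defined as follows, with all random choices independent.
\begin{itemize}
\item If $\sigma$ is a pattern, then $M=\sigma$ and $S=1$.
\item If $(\sigma,\tau)=(\Bg,\Bg)$, then $M$ is a uniformly random pattern and $S=0$.
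\item In the remaining cases, $M=\sigma$ and $S\sim\cB$.
\end{itemize}
If the pair is forcing then $T=1$, and otherwise $T\sim\cB$.
\end{definition}

Define $\test(M,S)=\Bg$ if $M$ is a pattern and $S=0$, and $\test(M,S)=M$ otherwise. Then $\sigma=\test(M,S)$ always holds. The record of a pair drawn from $\Pi$ has a product distribution
\[
\nu=\nu_0\times\cB\times\cB,
\]
where $\nu_0$ gives mass $60/64$ to $\Mid$, gives mass $1/64$ to $\Bg$, and spreads mass $3/64$ uniformly over the patterns.

\subsection{A Single Block}

For a nonempty set $V\subseteq\cY$ and a literal $\ell$, let $V_\ell$ be the set of members of $V$ that satisfy $\ell$. For $v\in V$ define
\[
\kappa_V(v)=\frac1{2|V|}+\frac1{2m}\sum_{\ell:\,v\in V_\ell}\frac1{|V_\ell|},
\]
and let $\kappa_V(v)=0$ for $v\notin V$. Each literal contributes at most $1/(2m)$ to the total mass, so $\sum_v\kappa_V(v)\le1$.

Let $v\in V$ and $\beta=|V|/2^d$. Exactly $d$ literals are satisfied by $v$, and each of them has $|V_\ell|\le2^{d-1}$. Hence
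\begin{equation}\label{eq:k1}
2^d\kappa_V(v)\ \ge\ \frac1{2\beta}+\frac12\ \ge\ \beta^{-1/2}\ \ge\ 1.
\end{equation}
Keeping a single summand instead gives, for every literal $\ell$ satisfied by $v$,
\begin{equation}\label{eq:k2}
2^d\kappa_V(v)\ \ge\ \frac1m\cdot\frac{2^{d-1}}{|V_\ell|}.
\end{equation}

The next claim says that we can always choose tests that two given sets pass, at an information cost that is covered by the deficiencies of these sets.

\begin{claim}\label{claim:block}
Let $\ell\in U\subseteq\cL$ and $v\in V\subseteq\cY$. There are a random pair of tests $(\sigma,\tau)$, a number $c\ge0$ and a bit $\chi$ with the following properties.
\begin{enumerate}
\item $U$ always passes $\sigma$ and $V$ always passes $\tau$. If $\chi=0$, the pair always lies in the support of $\Pi$. If $\chi=1$, it is always forcing and allows $g(\ell,v)$.
\item If $W$ is the record of the pair, then each of $\KL(\sigma\,\|\,\pi)$, $\KL(\tau\,\|\,\pi)$ and $\KL(W\,\|\,\nu)$ is at most $c$.
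\item $\displaystyle\log\frac m{|U|}+\log\bigl(2^d\kappa_V(v)\bigr)\ \ge\ 3c+\chi\cdot\frac{\log m}4$.
\end{enumerate}
\end{claim}
\begin{proof}
Let $\alpha=|U|/m$ and $\beta=|V|/2^d$, and let $\Gamma$ denote the left side of item 3.

\medskip\noindent\textbf{Case 1: both $U$ and $V$ pass $\Mid$.}
Set $\chi=0$. Let $\phi$ be the probability under $\Pi$ that $U$ fails the first test or $V$ fails the second. Draw $(\sigma,\tau)$ from $\Pi$ conditioned on both sets passing. This distribution has relative entropy $c:=\log\frac1{1-\phi}$ from $\Pi$, so item 2 follows by data processing.

A random literal of a random pattern is uniform in $\cL$. So $U$ fails a random pattern with probability at most $1-\alpha$. A random pattern can be generated by restricting a uniform assignment to a random set of variables. So $V$ fails a random pattern with probability at most $1-\beta$. Also, $U$ fails $\Bg$ only if $2(1-\alpha)\ge1$, and likewise for $V$. Since $\pi$ gives mass $1/64$ to patterns and $3/64$ to $\Bg$, we obtain $\phi\le\frac7{64}(2-\alpha-\beta)$. Moreover $\phi\le\frac4{64}$, since $(\Mid,\Mid)$ is passed. Therefore
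\[
3\ln\frac1{1-\phi}\le\frac{3\phi}{1-\phi}\le\frac{21}{60}(2-\alpha-\beta)\le\ln\frac1\alpha+\frac12\ln\frac1\beta .
\]
By Equation~\eqref{eq:k1}, this gives $3c\le\Gamma$.

\medskip\noindent\textbf{Case 2: $|U|<r$ or $|V|\le2^{d-r}$.}
Set $\chi=1$. Let $\ell^*$ be whichever of $\ell$ and its negation is satisfied by $v$, and let
\[
\Delta=d-1-\log|V_{\ell^*}|\ \ge\ 0 .
\]
Let $k=d/8$. Choose $v'$ uniformly from $V_{\ell^*}$. Independently, choose $K$ uniformly among the sets of $k$ variables that contain the variable of $\ell$. Let $\rho$ consist of the literals on $K$ that $v'$ satisfies. Then $V$ passes $\rho$, and $\ell^*\in\rho$. Set
\[
(\sigma,\tau)=\begin{cases}(\rho,\rho)&\text{if }g(\ell,v)=1,\\ (\bar\rho,\rho)&\text{if }g(\ell,v)=0.\end{cases}
\]
In both cases $\ell\in\sigma$, so item 1 holds by Claim~\ref{claim:free}.

Apply (F4) to the $d-1$ variables other than that of $\ell$. Since $\frac{k-1}{d-1}\le\frac18$, we get
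\[
\Ent(\rho)\ \ge\ \log\binom{d-1}{k-1}+\frac{k-1}{d-1}(d-1-\Delta)\ \ge\ \log\binom{d-1}{k-1}+k-1-\frac\Delta8 .
\]
The number of patterns is $\binom dk2^k=8\binom{d-1}{k-1}2^k$. Hence $\rho$ and $\bar\rho$ have relative entropy at most $4+\Delta/8$ from the uniform distribution on patterns. The record equals $(\sigma,1,1)$. The distribution $\pi$ spreads mass $1/64$ uniformly over patterns, and $\nu$ spreads mass $\frac3{64}\cdot\frac19=\frac1{192}$ uniformly over the triples $(\text{pattern},1,1)$. As $\log192<8$, item 2 holds with
\[
c:=12+\Delta/8 .
\]

It remains to check item 3. By Equations~\eqref{eq:k1} and~\eqref{eq:k2},
\[
\Gamma\ \ge\ \log\frac m{|U|}+\max\{0,\ \Delta-\log m\}.
\]
If $|U|<r$, we bound the maximum from below by $\frac38(\Delta-\log m)$ and obtain
\[
\Gamma-3c\ \ge\ \frac58\log m-\log(3\log m)-36\ \ge\ \frac14\log m,
\]
where the last step uses $\log m\ge128$. If $|V|\le2^{d-r}$, then $\Delta\ge3\log m-1$, and so
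\[
\Gamma-3c\ \ge\ \frac58\Delta-\log m-36\ \ge\ \frac78\log m-37\ \ge\ \frac14\log m.\qedhere
\]
\end{proof}

\subsection{Many Blocks}

Let $A$, $B$ and $(X,Y)$ be as in Theorem~\ref{thm:subcube}, and put $Z=G(X,Y)$. We generate random test sequences $\sigma$ and $\tau$, starting from the last block. We maintain the invariant that $X_{\le i}\in A_i$ and $Y_{\le i}\in B_i$. For $i=n,\dots,1$, do the following.
\begin{enumerate}
\item Let $U_i$ be the fiber of $A_i$ over $X_{<i}$, and let $V_i$ be the fiber of $B_i$ over $Y_{<i}$. By the invariant, $X_i\in U_i$ and $Y_i\in V_i$.
\item Apply Claim~\ref{claim:block} to $X_i\in U_i$ and $Y_i\in V_i$, obtaining $c_i$, $\chi_i$ and a distribution on pairs. Using fresh randomness, draw $(\sigma_i,\tau_i)$ from this distribution, and draw its record $W_i=(M_i,S_i,T_i)$.
\end{enumerate}
Both fibers pass their tests, so the invariant is preserved. In particular, $\sigma$ is always winning for $A$ and $\tau$ is always winning for $B$. Define
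\[
\cF=\{i:\chi_i=1\},\qquad\cK=\E\sum_{i=1}^nc_i .
\]
Thus $\cF$ is the set of forced blocks, and $\cK$ is the total information cost.

\begin{claim}\label{claim:cost}
Each of $\KL(\sigma\mid X,Y\,\|\,\pi^n)$, $\KL(\tau\mid X,Y\,\|\,\pi^n)$ and $\KL(W\mid X,Y\,\|\,\nu^n)$ is at most $\cK$.
\end{claim}
\begin{proof}
By the chain rule, the first quantity equals $\sum_i\KL(\sigma_i\mid X,Y,\sigma_{>i}\,\|\,\pi)$. By (F2), the $i$th summand does not decrease if we also condition on $\tau_{>i}$ and $W_{>i}$. After this conditioning it is at most $\E c_i$, by item 2 of Claim~\ref{claim:block}. The other two quantities are bounded in the same way.
\end{proof}

\begin{claim}\label{claim:budget}
$\cK+\frac{\log m}4\,\E|\cF|\le\defi(X)+\defi(Y)$.
\end{claim}
\begin{proof}
Fix a value of $\sigma$. This determines all the sets $A_i$. Consider the random walk that starts at the empty string, repeatedly appends a uniformly random element of the current fiber, and aborts if that fiber is empty. It reaches the string $X$ with probability $\prod_i1/|U_i|$. Applying (F1) for each value of $\sigma$ gives
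\[
\Ent(X\mid\sigma)\le\E\sum_i\log|U_i|.
\]
Also $\MI(X;\sigma)\le\cK$, by Claim~\ref{claim:cost} and (F2). Hence
\[
\defi(X)\ \ge\ \E\sum_i\log\frac m{|U_i|}-\cK .
\]
For Bob we use the walk that appends $v$ with probability $\kappa_V(v)$, where $V$ is the current fiber, and aborts with the remaining probability. The same argument gives
\[
\defi(Y)\ \ge\ \E\sum_i\log\bigl(2^d\kappa_{V_i}(Y_i)\bigr)-\cK .
\]
Add the two inequalities. By item 3 of Claim~\ref{claim:block}, the right side is at least $3\cK+\frac{\log m}4\E|\cF|-2\cK$.
\end{proof}

By Claim~\ref{claim:game}, the subcube that agrees with $Z$ on $\cF$ already lies in $G(A\times B)$. This subcube may reveal a lot about $Z$ through the location of $\cF$. We now replace $\cF$ by a subset that reveals little.

Write $M$, $S$ and $T$ for the sequences of the three components of the records. For $s\in\zo^n$, let $\test(M,s)$ be the sequence $(\test(M_i,s_i))_{i\in[n]}$. Among all $s$ for which $\test(M,s)$ is winning for $A$, let $S^*$ be the lexicographically first one that minimizes $|s\cap T|$. Such strings exist, because $\test(M,S)=\sigma$. Define
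\[
J=S^*\cap T,\qquad C^*=\{z\in\zo^n:\ z_i=Z_i\text{ for all }i\in\cF\cap J\}.
\]
Observe that $J$ is a function of $(M,T)$ alone.

\begin{claim}\label{claim:valid}
$C^*\subseteq G(A\times B)$ always holds.
\end{claim}
\begin{proof}
The sequence $\sigma^*=\test(M,S^*)$ is winning for $A$, and $\tau$ is winning for $B$. By Claim~\ref{claim:game}, it suffices to show that $(\sigma^*_i,\tau_i)$ allows $Z_i$ when $i\in\cF\cap J$, and is free otherwise.
\begin{itemize}
\item Suppose $M_i$ is not a pattern. Then $i\notin\cF$ and $\sigma_i^*=M_i=\sigma_i$, so the pair is free.
\item Suppose $M_i$ is a pattern and $i\notin\cF$. Then $(\sigma_i,\tau_i)$ is $(M_i,\Bg)$ or $(\Bg,\Bg)$. Thus $\tau_i=\Bg$, and $(\sigma^*_i,\tau_i)$ is free.
\item Suppose $i\in\cF$. Then $M_i=\sigma_i$ is a pattern and $T_i=1$. If $i\notin J$, then $S^*_i=0$, so $\sigma^*_i=\Bg$ and the pair is free. If $i\in J$, then $\sigma^*_i=\sigma_i$ and the pair allows $Z_i$.\qedhere
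\end{itemize}
\end{proof}

\begin{claim}\label{claim:info}
$\MI(C^*;Z)\le2\cK$.
\end{claim}
\begin{proof}
Let $a=\MI(W;X,Y)$ and $b=\KL(W\,\|\,\nu^n)$. Then $a+b\le\cK$, by Claim~\ref{claim:cost} and (F2). Since $\nu=\nu_0\times\cB\times\cB$, the chain rule and (F3) give
\[
\KL(S\mid M\,\|\,\cB^n)+\KL(T\mid M\,\|\,\cB^n)\le b .
\]
Fix a value of $M$. Every $s$ in the conditional support of $S$ makes $\test(M,s)$ winning for $A$. So for every such $s$ and every value of $T$ we have $|J|\le|s\cap T|$. Apply Claim~\ref{claim:coupling} to the conditional laws of $S$ and $T$, and average over $M$. This yields $\E|J|\le b$.

Given $(M,T)$, the subcube $C^*$ takes at most $3^{|J|}$ values, since it can fix only coordinates in $J$. Therefore
\[
\MI(C^*;Z)\le\MI(M,T;X,Y)+\Ent(C^*\mid M,T)\le a+b\log3\le2\cK.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:subcube}]
For a fixed subcube $C$, let $p(C)=\Pr[Z\in C]$. Conditioned on $C^*=C$, the string $Z$ lies in $C$. So its conditional law has relative entropy at least $\log(1/p(C))$ from its unconditional law. Averaging over $C$ gives $\E\log(1/p(C^*))\le\MI(C^*;Z)$. Since $\codim(C^*)\le|\cF|$, Claims~\ref{claim:info} and~\ref{claim:budget} imply
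\[
\E\left[\log\frac1{p(C^*)}+\frac{\log m}2\,\codim(C^*)\right]\le2\cK+\frac{\log m}2\,\E|\cF|\le2\bigl(\defi(X)+\defi(Y)\bigr).
\]
Some value of $C^*$ satisfies this bound, and that value lies in $G(A\times B)$ by Claim~\ref{claim:valid}.
\end{proof}

\section{Composition with Index}\label{sec:lifting}

We first turn Theorem~\ref{thm:subcube} into a statement about all entries of a rectangle outside a few rows and columns. Statements of this form were proved for polynomial-size gadgets in~\cite{GKPW19,GGKS20}, and the way we use ours follows these works.

\begin{claim}\label{claim:rect}
Let $m\ge m_0$ be a power of two, let $L\ge1$ be an integer, and let $R\subseteq\cL^n\times\cY^n$ be a rectangle. There are a DNF $\varphi$ and sets $E\subseteq\cL^n$ and $E'\subseteq\cY^n$ such that:
\begin{enumerate}
\item $\varphi$ has at most $nL^4$ terms, each of width at most $8\log L/\log m$;
\item every $z$ that satisfies $\varphi$ lies in $G(R)$;
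\item if $(x,y)\in R$, $x\notin E$ and $y\notin E'$, then $G(x,y)$ satisfies $\varphi$;
\item $|E|/|\cL^n|+|E'|/|\cY^n|<1/L$.
\end{enumerate}
\end{claim}
\begin{proof}
Call a distribution $\mu$ on $R$ \emph{admissible} if it gives each row mass at most $L/|\cL^n|$ and each column mass at most $L/|\cY^n|$. The admissible distributions form a polytope, and both marginals of each have deficiency at most $\log L$. Let $\mathcal C$ be the set of subcubes of $G(R)$ of codimension at most $8\log L/\log m$. By Theorem~\ref{thm:subcube}, for every admissible $\mu$ some $C\in\mathcal C$ satisfies $\mu(G^{-1}(C))\ge L^{-4}$.

If there is no admissible distribution, let $\varphi$ be the empty DNF. Otherwise, the minimax theorem gives a distribution $\theta$ on $\mathcal C$ such that
\[
\Pr_{(x,y)\sim\mu,\ C\sim\theta}[G(x,y)\in C]\ge L^{-4}\qquad\text{for every admissible }\mu .
\]
Call $z$ \emph{heavy} if $\Pr_{C\sim\theta}[z\in C]\ge L^{-4}$. The support of every admissible distribution then contains a pair with a heavy image. Now draw $nL^4$ subcubes independently from $\theta$. A heavy string is missed by all of them with probability at most $e^{-n}<2^{-n}$. So some choice of the subcubes covers all heavy strings, and we let $\varphi$ be their disjunction. Items 1 and 2 hold in either case.

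Let $N\subseteq R$ be the set of pairs whose image does not satisfy $\varphi$. No admissible distribution is supported on $N$. Form a network with an edge of capacity $1/|\cL^n|$ from the source to each row, an edge of capacity $1/|\cY^n|$ from each column to the sink, and an edge of infinite capacity from $x$ to $y$ for each $(x,y)\in N$. A flow of value at least $1/L$, once normalized, would be an admissible distribution supported on $N$. Hence there is a cut of capacity less than $1/L$. Let $E$ and $E'$ be the rows and columns whose edges are cut. Every pair in $N$ has its row in $E$ or its column in $E'$, which gives items 3 and 4.
\end{proof}

\subsection{Decision Lists}

The following simulation replaces each rectangle of a list by a DNF, without reference to the labels. We write $\IND_m^n$ for the blockwise application of $\IND_m$.

\begin{theorem}\label{thm:sim}
Let $m\ge m_0$, and let $R_1,\dots,R_L$ be rectangles that cover the domain of $\IND_m^n$. There are DNFs $\varphi_1,\dots,\varphi_L$, each with at most $nL^4$ terms of width at most $9\log L/\log m$, with the following property. Every $z\in\zo^n$ satisfies some $\varphi_j$. Moreover, if $j$ is the least such index, then some input $(x,y)$ with $\IND_m^n(x,y)=z$ lies in $R_j$ and in none of $R_1,\dots,R_{j-1}$.
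\end{theorem}
\begin{proof}
Let $m'$ be the largest power of two that is at most $m$. Restrict each block to a submatrix equal to the gadget $g$ with parameter $m'$. Since $8/\log m'\le9/\log m$, it suffices to construct DNFs of width at most $8\log L/\log m'$ for the restricted rectangles.

Let $\Omega_0=\cL^n\times\cY^n$. For $j=1,\dots,L$, apply Claim~\ref{claim:rect} to the rectangle $R_j\cap\Omega_{j-1}$ to obtain $\varphi_j$, $E_j$ and $E'_j$. Let $\Omega_j$ be the rectangle obtained from $\Omega_{j-1}$ by deleting the rows in $E_j$ and the columns in $E'_j$. By item 3 of the claim,
\begin{equation}\label{eq:cover}
(x,y)\in R_j\cap\Omega_j\ \Longrightarrow\ G(x,y)\text{ satisfies }\varphi_j .
\end{equation}

Fix $z$. The densities of all the deleted sets sum to less than $1$, and the uniform distribution on $G^{-1}(z)$ has uniform marginals. So $\Omega_L$ contains a pair with image $z$. This pair lies in some $R_j$, and hence $z$ satisfies $\varphi_j$ by Equation~\eqref{eq:cover}.

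Now let $j$ be the least index such that $z$ satisfies $\varphi_j$. By item 2 of Claim~\ref{claim:rect}, some $(x,y)\in R_j\cap\Omega_{j-1}$ has image $z$. For every $i<j$ this pair lies in $\Omega_i$. If it also lay in $R_i$, then $z$ would satisfy $\varphi_i$ by Equation~\eqref{eq:cover}, contrary to the choice of $j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:list}]
Apply Theorem~\ref{thm:sim} to the given list. Write down the terms of $\varphi_1,\dots,\varphi_L$ in this order, and give each term of $\varphi_j$ the label of $R_j$. The resulting list has at most $nL^5$ terms. Its output on $z$ equals the output of the rectangle list on some preimage of $z$, and is therefore valid.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tight}]
The preimage of a term of width at most $w$ is a union of at most $m^w$ rectangles, one for each value of Alice's pointers on its variables. This gives the first inequality. The second follows from Theorem~\ref{thm:list}.

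Now let $f$ be a total function. Removing irrelevant variables changes neither measure, and both measures are zero if $f$ is constant. So assume that $f$ depends on all of its $n\ge1$ variables. We use the standard argument that the rows of $f\circ\IND_m$ are distinct (compare~\cite{MSS22}). Let $x_i\ne x'_i$, and choose $z$ such that flipping $z_i$ changes $f$. Let $y_j$ be the constant string with value $z_j$ for each $j\neq i$. Let $y_i$ have the value $z_i$ at position $x_i$ and the value $1-z_i$ at position $x'_i$. Then the rows $x$ and $x'$ differ in the column $y$.

A matrix computed by a list of $L$ rectangles has at most $2^L$ distinct rows. Hence $2^L\ge m^n$, and so $\log n\le\DLcc(f\circ\IND_m)$.
\end{proof}

\begin{remark}
The simulation keeps the order of the labels, so it does not increase the number of alternations between them. This covers the levels of the Boolean hierarchy. The case of a single alternation says that a cover of the $1$-inputs of $f\circ\IND_m$ by $L-1$ rectangles yields a DNF for $f$ of width $O(\log L/\log m)$ with at most $nL^5$ terms.
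\end{remark}

\subsection{Protocols with an NP Oracle}

\begin{proof}[Proof of Theorem~\ref{thm:pnp}]
We begin with the known conversion of a protocol into a list~\cite{PSS14,GKPW19}. Order the leaves so that, at every node, the leaves below the yes-child precede those below the no-child. To each leaf, assign all rectangles obtained by choosing one rectangle at every node where the path to that leaf answers yes, and intersecting the chosen rectangles. The empty intersection is the whole domain. A leaf at depth $h$ receives at most $2^{c-h}$ rectangles, so the total is at most $2^c$ by Kraft's inequality. List these rectangles in the order of their leaves.

Every input lies in a rectangle of the leaf that it reaches. It lies in no rectangle of an earlier leaf, because the path to an earlier leaf answers yes at a node where the input answers no. Thus the first rectangle containing an input belongs to the leaf that the input reaches.

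Apply Theorem~\ref{thm:sim} to this list. For each leaf $u$, let $\psi_u$ be the disjunction of the DNFs of its rectangles. It has width at most $9c/\log m$. Every $z$ satisfies some $\psi_u$. The first such leaf $u$ is reached by some preimage of $z$, so its label is valid for $z$.

Keep the tree and its leaf labels. At each internal node, query the disjunction of $\psi_u$ over the leaves $u$ below the yes-child. Suppose the first satisfied leaf lies below the current node. If it lies below the yes-child, the answer is yes. If it lies below the no-child, then all leaves below the yes-child precede it, and the answer is no. So the new tree reaches the first satisfied leaf and computes $f$. Its depth is at most $c$, and hence its cost is at most $9c^2/\log m$.
\end{proof}

\subsection{Odd-Max-Bit}

\begin{proof}[Proof of Corollary~\ref{cor:omb}]
For the upper bound, split $[N]$ into $2^{t-1}$ consecutive intervals, possibly empty, of length at most $\lceil N/2^{t-1}\rceil$. The question whether the two sets have a common element at or after a given position is a union of at most $N$ rectangles. A binary search with $t-1$ such queries finds the interval containing the last common element, or the first interval if there is none. The final query asks whether this interval contains a common element and the last one is odd. It needs one rectangle for each value of Alice's bits on the interval. The total cost is $O(N/2^t+t\log(2N))$.

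For the lower bound, consider a protocol of depth at most $t$ and cost $c$. We have $c\ge1$, since the function is not constant. Let $m=m_0$ and $n=\lfloor N/(2m)\rfloor$. We show that
\begin{equation}\label{eq:omb}
n<2^t(2c+2),
\end{equation}
which implies $N<8m\cdot2^tc$. We may assume $n\ge1$.

Split the first $2mn$ positions into $n$ consecutive groups of size $2m$. In the $i$th group, use only the $m$ positions that have the same parity as $i$. On these positions Alice writes the indicator vector of $x_i$, and Bob writes $y_i$. All other bits are $0$. This turns the protocol into one for $\OMB_n\circ\IND_m$. The DNFs $\psi_u$ from the proof of Theorem~\ref{thm:pnp} then form a decision list for $\OMB_n$ consisting of at most $2^t$ DNFs, each of width at most $c$.

Let $z$ be a string whose last $1$ is at position $p\le n-(2c+2)$, where $p=0$ if $z=0^n$. Take the first DNF that $z$ satisfies, and a satisfied term of it. Among the positions $p+1,\dots,p+2c+2$, exactly $c+1$ have parity opposite to that of $p$. One of these does not occur in the term. Setting this bit to $1$ changes the value of $\OMB_n$ and keeps the term satisfied. So the first satisfied DNF moves strictly earlier in the list.

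If Equation~\eqref{eq:omb} were false, we could start from $0^n$ and take this step $2^t$ times. That is impossible in a list of at most $2^t$ DNFs.
\end{proof}

\appendix
\section{Derivation of Claim~\ref{claim:coupling}}\label{app:coupling}

We use the coordinate-by-coordinate coupling of Marton~\cite{Mar86}. Let $\delta(p)$ be the relative entropy from $\cB$ of a bit with mean $p$. Pinsker's inequality gives $\delta(p)\ge2(p-1/3)^2$. Since $(t+1/6)^2\ge2t/3$ for every real $t$, taking $t=p-1/2$ shows that
\begin{equation}\label{eq:pinsker}
\max\{0,\ p-1/2\}\le\delta(p).
\end{equation}

Suppose that $S_{<i}$ and $T_{<i}$ have been generated. Let $p_i$ be the probability under $\mu$ that bit $i$ is $1$, given the prefix $S_{<i}$. Define $p'_i$ from $\mu'$ and $T_{<i}$ in the same way. Draw a fresh uniform $\xi\in[0,1]$. Set $S_i=1$ if $\xi<p_i$, set $T_i=1$ if $\xi>1-p'_i$, and set the bits to $0$ otherwise. The resulting strings have laws $\mu$ and $\mu'$.

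Given the prefixes, both bits equal $1$ with probability $\max\{0,p_i+p'_i-1\}$. By Equation~\eqref{eq:pinsker}, this is at most $\delta(p_i)+\delta(p'_i)$. Summing over $i$ and applying the chain rule gives
\[
\E|S\cap T|\ \le\ \sum_{i=1}^n\E\bigl[\delta(p_i)+\delta(p'_i)\bigr]\ =\ \KL(\mu\,\|\,\cB^n)+\KL(\mu'\,\|\,\cB^n),
\]
which proves the claim.

\end{document}
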